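# Systolic freedom modulo 2: almost linear systoles in dimension four, and freedom of every manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge4$ we construct closed $n$-manifolds of bounded geometry and volume $V\to\infty$ whose mod 2 systoles in all degrees $2,\dots,n-2$ are finite and at least $cV/\log^2V$. This determines the optimal exponent of mod 2 systolic freedom in every dimension and degree. The construction realizes the lifted product of Panteleev and Kalachev as a mapping torus. We then show that every closed manifold of dimension at least 3 is systolically free mod 2 in every pair of complementary degrees. This includes $\mathbb{CP}^2$, answering a 1999 question of Freedman, and $\mathbb{RP}^3$.

## 1. Introduction

Manifolds are smooth, and homology has coefficients in $\mathbb F_2$ unless stated otherwise. The systole $\operatorname{sys}_k(M)$ of a closed Riemannian $n$-manifold is the infimum of the volumes of Lipschitz $k$-cycles that are nonzero in $H_k(M)$. We say that $M$ has *bounded geometry* if its sectional curvatures lie in $[-1,1]$ and its injectivity radius is at least 1.

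Loewner's torus inequality suggests the bound
$$\operatorname{sys}_k\cdot\operatorname{sys}_{n-k}\le C\operatorname{vol}.\tag{1}$$
Its failure is called *systolic freedom*. Over $\mathbb Z$, freedom is well understood [G, BK, BKS, KS]. Modulo 2, Gromov expected (1) to hold, and Freedman [F] found the first counterexamples. Two problems remained.

**How badly can (1) fail in bounded geometry?** Write $V$ for the volume. Every finite systole is then $O(V)$. The best previous results I know are these.

- In dimension 4, Freedman, Meyer and Luo [FML] obtained $\operatorname{sys}_2\gtrsim V^{1/2}(\log V)^{1/4}$.
- For $k\ge4$ and $n-k\ge7$, Freedman and Hastings [FH] used quantum codes to make both systoles at least $V/\operatorname{polylog}V$.
- For $k=1$, Alpert, Balitskiy and Guth [ABG] proved $\operatorname{sys}_1\operatorname{sys}_{n-1}\le C_{n,\varepsilon}V^{1+\varepsilon}$. They explicitly left $k=2,3$ undecided.
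- For $(k,n-k)=(2,14)$, Frączyk and Lowe [FL] obtained a product of at least $V^{1+\beta}$ for some $\beta>0$.

**Which manifolds are free?** Freedman proved freedom for $S^1\times S^2$ and $S^2\times S^2$, and noted that further examples follow from these. Chen [C] treated $\mathbb{RP}^3\#\mathbb{RP}^3$. Freedman asked about $\mathbb{CP}^2$, where the known method fails because a crucial map has even degree. Katz and Suciu [KS, §2] record both $\mathbb{CP}^2$ and $\mathbb{RP}^3$ as open.

**Theorem A.** For every $n\ge4$ there are $c>0$ and closed connected orientable $n$-manifolds $M$ of bounded geometry, with volume $V\to\infty$, such that
$$H_k(M)\ne0\quad\text{and}\quad \operatorname{sys}_k(M)\ge \frac{cV}{\log^2V}\qquad\text{for all }2\le k\le n-2.$$

Together with [ABG], this shows that the optimal exponent of $V$ in (1) is 1 for $k\in\{1,n-1\}$ and **2 for every other $k$**. Triangulating the 4-manifolds gives homological quantum LDPC codes of length $N$ and distance $\Omega(N/\log^2N)$, compared with $N^{1/2}(\log N)^{1/4}$ in [FML].

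**Theorem B.** Let $X$ be any closed connected manifold of dimension $n\ge3$. Let $1\le k\le n-1$ with $H_k(X)\neq0$. Then
$$\inf_g\frac{\operatorname{vol}(X,g)}{\operatorname{sys}_k(X,g)\operatorname{sys}_{n-k}(X,g)}=0 .$$

The topology varies in Theorem A, and Theorem B gives no curvature control. I do not know whether the logarithms in Theorem A can be removed.

**Method.** Panteleev and Kalachev [PK] take an expanding classical code with a cyclic symmetry whose order is exponential in the size of the quotient. They form its twisted product with a circle; see also [HHO].

Building manifolds from codes is the idea of [FH], where the whole quantum code is realized by handles in high dimension. We realize only the classical code, as the equivariant linking matrix of a link in a cyclic cover of a mod 2 homology sphere. This is already possible in dimension 3. The mapping torus of the deck transformation then performs the lifted product.

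For Theorem B, the new ingredient in the middle degrees is to spread each homology class over many small copies of $X$. This avoids the parity obstruction.

## 2. Tools

We use two standard facts; see [FF], [FH, Theorem 1.1.1] and [ABG, §1].

**(T)** A closed $n$-manifold of bounded geometry has a triangulation of bounded degree, with simplices of diameter at most 1, that is $C_n$-bi-Lipschitz to the same complex built from standard simplices.

**(FF)** Let $K$ be a finite complex of standard simplices, of dimension at most $n$, and let $P$ be a subcomplex. Every Lipschitz $k$-cycle $z$ in $K$ is homologous to a simplicial cycle with at most $C_n\operatorname{vol}(z)$ simplices, of which at most $C_n\operatorname{vol}(z\setminus P)$ are not in $P$.

The last clause holds because the Federer–Fleming deformation pushes the part of a cycle in an open simplex into the faces of that simplex.

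**Lemma 1.** Let $M^n$ be closed with bounded geometry. Let $(S_j)$ be singular $k$-chains such that each unit ball meets at most $D$ of their supports. For every Lipschitz $(n-k)$-cycle $z$, the Poincaré dual of $[z]$ has a representative cocycle that is nonzero on at most $C_nD\operatorname{vol}(z)$ of the $S_j$.

*Proof.* By (T) and (FF), $z$ is homologous to a cycle supported on a union $Z$ of at most $C_n\operatorname{vol}(z)$ simplices. Its dual comes from $H^k(M,M\setminus Z)$. It is therefore represented by a cocycle vanishing on all chains that miss $Z$. ∎

Let $R=\mathbb F_2[x]/(x^\ell-1)$, with weights measured in the monomial basis. For a $b\times a$ matrix $A$ over $R$, let $L(A)$ be the complex
$$R^a\xrightarrow{\ h\mapsto((1+x)h,\,Ah)\ }R^a\oplus R^b\xrightarrow{\ (u,v)\mapsto Au+(1+x)v\ }R^b .$$
We call its three terms top, middle and bottom.

**Theorem PK** ([PK], Propositions 1 and 2 and the proof of Theorem 1). There are constants $w,C$ and $0<\gamma\le1$ with the following property. For every $\ell\ge2$ there is a matrix $A$ with $b<a\le C\log\ell$, and at most $w$ monomials in each row and column, such that every nontrivial middle cycle and every nontrivial middle cocycle of $L(A)$ has weight at least $\gamma\ell$.

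Let $A^*$ be the transpose of $A$ with $x$ replaced by $x^{-1}$. The dual of $L(A)$ is isomorphic to $L(A^*)$, using the identity on top, $(u,v)\mapsto(xv,u)$ in the middle, and multiplication by $x$ at the bottom. These maps preserve weight, so $L(A^*)$ satisfies the same bounds.

## 3. Proof of Theorem A

Put $d=n-1$ and $\ell=3^r$, and take $A$ from Theorem PK. All constants in this section depend only on $n$. "Finitely many types" means a finite list independent of $r$.

### Step 1. A graph in a slab

The Tanner graph of $A$ has a vertex for each column $i$ and each row $j$. It has an edge $e$ from $i$ to $j$ for each monomial $x^{s_e}$ of $A_{ji}$.

Give the edges at column $i$ distinct numbers $\xi_e\in\{wi+1,\dots,wi+w\}$, and those at row $j$ distinct numbers $\eta_e\in\{wj+1,\dots,wj+w\}$. Embed the graph in $\mathbb R^3\subset\mathbb R^d$ by drawing $e$ as the polygonal path
$$(wi,-1,0),\ (\xi_e,0,0),\ (\xi_e,\eta_e,0),\ (\xi_e,\eta_e,1),\ (0,\eta_e,1),\ (-1,wj,1).$$

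For each integer $2\le p\le n/2$, take a copy translated by $(0,0,3p)$. In this copy label the columns by $k_v=p$ and the rows by $k_v=n-p$. Let $\Gamma_0$ be the union of the copies.

Subdivide each path at its corners, and cut its two long sides into unit segments. If necessary, bisect its vertical segment so that the number of segments is odd. Call the resulting graph $\Gamma$. Extend the labels so that $k_v+k_{v'}=n$ for adjacent vertices.

The graph $\Gamma$ has $O(\log^2\ell)$ vertices and finitely many local types up to translation. It lies well inside a slab $[-L,L]^2\times[-C,C]^{d-2}$ with $L=O(\log\ell)$.

Regard this slab as a face of the box $[-L,L]^2\times[-C,C]^{d-1}$. Round the corners of the box in a manner independent of $L$. Its boundary is then a sphere $S^d$ of volume $O(\log^2\ell)$, flat near $\Gamma$, with uniformly controlled curvature and injectivity radius.

### Step 2. A homology sphere carrying the shifts

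Let $U=S^1\times D^{d-1}$, and view $S^1\subset\mathbb C\subset\mathbb R^{d-1}$. The map
$$\phi(z,y)=(z^3,\ z/2+y/10)$$
embeds $U$ in its interior. Put
$$W_r=U\setminus\operatorname{int}\phi^r(U),\qquad T_r=W_r\cup_{\phi^r|\partial U}(D^2\times S^{d-2}).$$
Thus $T_r$ consists of $r$ copies of $W_1$ and a cap, and $\partial T_r=S^1\times S^{d-2}$. It has two useful properties.

(a) *The class in $H^1(\partial T_r;\mathbb Z/\ell)$ pulled back from the generator for $S^1$ extends over $T_r$.* The projection $U\to S^1$ extends it over $W_r$. On $\phi^r(\partial U)$ this projection is $(z,y)\mapsto z^\ell$, so the class vanishes there and extends over the cap.

(b) *The closed manifold $(S^1\times D^{d-1})\cup_\partial T_r$ is a mod 2 homology sphere.* Since $\ell$ is odd, $\phi^r$ is a mod 2 homology equivalence. By excision and duality, $W_r$ is a mod 2 homology cobordism. Hence $(S^1\times D^{d-1})\cup W_r$ has the homology of a circle, generated by $\phi^r(S^1\times\mathrm{pt})$. The cap adds a 2-cell killing this generator, and a $d$-cell.

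For each edge $e$ of $\Gamma_0$, take a round $(d-2)$-sphere $\mu_e$ of radius $1/10$ encircling its vertical segment, one quarter of the way up. These spheres lie in disjoint balls. Replace a thin, standardly framed neighbourhood $D^2\times S^{d-2}$ of each $\mu_e$ by $T_r$. The result $\Sigma$ is a connected sum of the manifolds in (b). It is therefore an orientable mod 2 homology sphere containing $\Gamma$.

By (a), the class $\sum_e s_e\operatorname{lk}(\cdot,\mu_e)$ extends to an element of $H^1(\Sigma;\mathbb Z/\ell)$. Let $\tilde\Sigma\to\Sigma$ be the associated $\mathbb Z/\ell$-cover, and let $\tilde\Gamma_0,\tilde\Gamma$ be the preimages of the graphs. With suitable orientations of the $\mu_e$, the lifts of $e$ join $(i,t)$ to $(j,t+s_e)$, for $t\in\mathbb Z/\ell$.

### Step 3. Surgery on a link

For each vertex $v$ of $\Gamma$, choose an embedded $k_v$-disc $D_v$ in a thin neighbourhood of the half-edges at $v$. Discs of nonadjacent vertices are to be disjoint. Discs of adjacent vertices are to meet in a single clasp, with local model
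$$D_v=\{t\le1,\ y'=0\},\qquad D_{v'}=\{t\ge-1,\ y=0\}$$
in coordinates $(t,y,y')\in\mathbb R\times\mathbb R^{k_v-1}\times\mathbb R^{k_{v'}-1}=\mathbb R^d$.

To construct them, put two small clasped discs at the midpoint of each segment. Then join the discs belonging to $v$ to a small disc at $v$, using thin bands along the half-edges. Make these choices once for each local type.

The spheres $\partial D_v$ are disjoint. Choose disjoint tubular neighbourhoods $N_v=S^{k_v-1}\times D^{n-k_v}$, framed by the discs. We arrange that $D_v$ meets $N_v$ in $S^{k_v-1}$ times a radius, and that each adjacent $D_{v'}$ meets $N_v$ in one normal disc.

Replace every $N_v$ by
$$N'_v=D^{k_v}\times S^{n-k_v-1}.$$
This gives a closed connected orientable $d$-manifold $B$. Each $N_v$ lifts to $\tilde\Sigma$, since $\partial D_v$ is null-homotopic. Surgery on all the lifts gives a $\mathbb Z/\ell$-cover $\tilde B\to B$. Let $\tau$ be its generating deck transformation.

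Let $c_v=0\times S^{n-k_v-1}\subset N'_v$. Let $\hat D_v$ be the union of three kinds of pieces:

- the part of $D_v$ outside all the tubes;
- the disc $D^{k_v}\times\mathrm{pt}\subset N'_v$ that caps its outer boundary;
- for each neighbour $v'$, the cylinder (radius) $\times\,S^{k_v-1}\subset N'_{v'}$ joining the corresponding puncture to $c_{v'}$.

Choosing fundamental chains, we have
$$\partial\hat D_v=\sum_{v'\sim v}c_{v'}.\tag{2}$$
For $y\in\operatorname{int}D^{k_v}$ off the finitely many radii used, put $c_v(y)=y\times S^{n-k_v-1}$. This sphere meets $\hat D_v$ transversally in one point. It misses all other $\hat D_u$ and all $c_u$.

For any of our labelled graphs $\Theta$, let $E(\Theta)$ be the complex with generators $\mathbf d_v$ of degree $k_v$ and $\mathbf c_v$ of degree $n-k_v-1$, where
$$\partial\mathbf d_v=\sum_{\text{edges }vv'}\mathbf c_{v'},\qquad\partial\mathbf c_v=0.$$
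By (2), we have a chain map from $E(\Gamma)$ to the singular complex $S_*(B)$.

**Lemma 2.** This map is surjective on $H_k$ for $1\le k\le d-1$.

*Proof.* Let $Y=\Sigma\setminus\bigcup\operatorname{int}N_v$. Since $\Sigma$ is a homology sphere, the exact sequence of $(\Sigma,Y)$ gives two facts. The meridians $m_v=\mathrm{pt}\times S^{n-k_v-1}$ form a basis of $\bigoplus_{j=1}^{d-2}H_j(Y)$. The boundaries $\partial N_v$ span $H_{d-1}(Y)$. In $B$, the sphere $m_v$ is homologous to $c_v$, and $\partial N_v$ bounds. So every class coming from $H_k(Y)$ is in the image of our map.

For $k<d$, the discs $D^{k_v}\times\mathrm{pt}$ with $k_v=k$ form a basis of $H_k(B,Y)$. The boundary of such a disc is homologous in $Y$ to $\sum_{v'\sim v}m_{v'}$.

Suppose $z\in H_k(B)$ maps to the sum of the discs indexed by a set $S$. Independence of the meridians shows that $\sum_{v\in S}\mathbf d_v$ is a cycle. The cylinders in $\hat D_v$ contribute nothing to its class in $H_k(B,Y)$, because $H_1(D^j,\partial D^j)=0$ for $j\ge2$. Hence $z+[\sum_{v\in S}\hat D_v]$ comes from $H_k(Y)$. ∎

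Next we undo the subdivision. Define $E(\Gamma_0)\to E(\Gamma)$ by $\mathbf c_v\mapsto\mathbf c_v$ and
$$\mathbf d_v\mapsto\mathbf d_v+\sum(\mathbf d_{v_2}+\mathbf d_{v_4}+\dots+\mathbf d_{v_{2t}}),$$
where the sum is over the subdivided edges $v=v_0,v_1,\dots,v_{2t+1}$ at $v$. This is a chain map by telescoping.

The map is injective. The differential of its cokernel is given by adjacency matrices of paths with an even number of vertices, and these matrices are invertible mod 2. So the map is a quasi-isomorphism.

Composing the two maps and lifting gives an $R$-linear chain map
$$E:=E(\tilde\Gamma_0)\longrightarrow S_*(\tilde B),$$
where $x$ acts as $\tau$. By Step 2, $E$ is the direct sum over $2\le p\le n/2$ of two complexes: $A:R^a\to R^b$ in degrees $p,p-1$, and $A^*:R^b\to R^a$ in degrees $n-p,n-p-1$.

### Step 4. The mapping torus

Let
$$M_0=\tilde B\times[0,1]\big/\,(y,1)\sim(\tau y,0).$$
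It is a connected orientable $n$-manifold and a principal circle bundle over $B$.

For a complex $Q$ of free $R$-modules, put
$$\operatorname{Cone}(Q)_k=Q_k\oplus Q_{k-1},\qquad\partial(u,v)=(\partial u+(1+x)v,\ \partial v).$$
The map $(u,v)\mapsto u\times0+v\times[0,1]$ is a quasi-isomorphism $\operatorname{Cone}(S_*(\tilde B))\to S_*(M_0)$, by the Wang sequence. We obtain a chain map
$$\iota:\mathcal L:=\operatorname{Cone}(E)\to S_*(M_0).$$
Here $\mathcal L$ is the direct sum over $p$ of $L(A)$ with middle degree $p$ and $L(A^*)$ with middle degree $n-p$.

**Lemma 3.** The map $\iota$ is surjective on $H_k$ for $2\le k\le n-2$.

*Proof.* Since $\ell$ is odd, $J=1+x+\dots+x^{\ell-1}$ is idempotent. Multiplication by $1+x$ is zero on $JR$ and invertible on $(1+J)R$. Writing $\bar Q=Q/(1+x)Q$, we get a natural isomorphism
$$H_k(\operatorname{Cone}Q)\cong H_k(\bar Q)\oplus H_{k-1}(\bar Q).$$
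For our two complexes, $\bar Q$ is $E(\Gamma_0)$ and $S_*(B)$ respectively. Both $k$ and $k-1$ lie in the range of Lemma 2. ∎

### Step 5. Removing the top homology

The top terms of $\mathcal L$ may contain nontrivial cocycles of small weight. We remove them by surgery.

In each summand, choose a set of top generators $(0,\mathbf d_v)$ such that restriction to these coordinates is an isomorphism on the space of top cycles. Let $I$ be the union of these sets. The remaining generators span a subcomplex $\mathcal L'$.

**Every nontrivial cocycle of $\mathcal L'$ has weight at least $\gamma\ell$.** It suffices to check this in each summand.

- The top homology, and hence the top cohomology, is now zero.
- Each deleted generator is congruent, modulo top cycles, to a sum of retained generators. So the middle boundaries are unchanged, and Theorem PK still applies.
- A bottom cocycle vanishes on the image of $1+x$, so it is shift invariant. If nonzero, it has weight at least $\ell$.

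For $v\in I$, let $\sigma_v=c_v(y)\times\{1/2\}\subset M_0$. It has a standard thin neighbourhood $S^{n-k_v-1}\times D^{k_v+1}$. The sphere $\sigma_v$ meets $\iota(0,\mathbf d_v)$ transversally once, and its neighbourhood misses the images of all other generators.

Let $M^\circ$ be the complement of these neighbourhoods, and let $M$ be the result of surgery on all the $\sigma_v$. Then $M$ is connected and orientable, and $\iota(\mathcal L')$ is supported in $M^\circ\subset M$.

**Lemma 4.** For $2\le k\le n-2$, the map $H_k(\mathcal L')\to H_k(M)$ is surjective, and $H_k(M)\neq0$.

*Proof.* For $j<n$, the map $H_j(M_0)\to H_j(M_0,M^\circ)$ records intersection numbers with the $\sigma_v$. On $\iota(z)$ these numbers are the $I$-coordinates of $z$. By the choice of $I$, the map is surjective. Consequently $H_k(M^\circ)\to H_k(M_0)$ is injective, and the $\sigma_v$ are linearly independent in $H_*(M_0)$.

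By Lemma 3, a class of $H_k(M^\circ)$ equals some $[\iota(z)]$ in $M_0$. The $I$-coordinates of $z$ vanish, so $z\in\mathcal L'$. By injectivity, the class equals $[\iota(z)]$ already in $M^\circ$.

The group $H_k(M,M^\circ)$ has a basis of surgery discs. Their boundaries are parallel to the $\sigma_v$ and hence independent. So $H_k(M^\circ)\to H_k(M)$ is onto, which proves surjectivity.

Since $a>b$, there is $0\ne u\in\mathbb F_2^a$ with $A(1)u=0$. In the copy labelled $p$, the element $(Ju,0)$ is a $p$-cycle of $\mathcal L'$. Choose a column $v$ with $u_v=1$, and a second parallel sphere $c_v(y')\subset B$ with $y'$ away from $y$. Its preimage in $M_0$ is a closed $(n-p)$-manifold contained in $M^\circ$. It meets $\iota(Ju,0)$ transversally in $\ell$ points. As $\ell$ is odd, $H_p(M)$ and $H_{n-p}(M)$ are both nonzero. ∎

### Step 6. The metric

We obtained $B$ from the rounded box by replacing disjoint regions. The inserted material consists of $O(\log^2\ell)$ pieces $N'_v$ and $O(\log\ell)$ towers with $r+1$ pieces each. The pieces and gluing maps have finitely many types.

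Choose compatible metrics once for each type, extending the flat metric outside. Then $B$ has volume $O(\log^2\ell)$, with uniformly controlled curvature and injectivity radius.

Give $M_0$ the locally product metric. The $O(\log\ell)$ surgeries of Step 5 also have finitely many types, and we treat them in the same way. After scaling by a constant, $M_0$ and $M$ have bounded geometry, and their volumes lie between $c\ell$ and $C\ell\log^2\ell$.

The image under $\iota$ of a generator is a sum of lifts of chains $\hat D_v$ or $c_v$, multiplied by $0$ or by $[0,1]$. Each such piece is used by at most one generator, and a unit ball meets boundedly many pieces. So Lemma 1 applies with bounded $D$.

Let $2\le k\le n-2$, and let $z$ be a nontrivial $(n-k)$-cycle in $M$. Take its dual cocycle $\alpha$ from Lemma 1. By Lemma 4, $\alpha\circ\iota$ is a nontrivial cocycle of $\mathcal L'$. Therefore
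$$\gamma\ell\le|\alpha\circ\iota|\le C\operatorname{vol}(z).$$
Since $\ell\ge cV/\log^2V$, Theorem A follows. ∎

## 4. Prescribing the topology

The next proposition is a version of the pull-back method of Babenko, Katz and Suciu [BK, BKS], combined with the Hopf trick as used in [Br]. We prove the form we need.

Let $X$ be a closed connected $n$-manifold with $n\ge3$. Let $T$ be a connected CW complex with finite skeleta, and let $f:X\to T$ be surjective on $\pi_1$.

Define a coefficient system $\mathcal O$ on $T$ as follows. If the orientation character of $X$ factors through $\pi_1T$, let $\mathcal O$ be $\mathbb Z$ twisted by that character. Otherwise let $\mathcal O=\mathbb F_2$. In both cases we have a class $f_*[X]\in H_n(T;\mathcal O)$.

**Proposition 5.** Let $P$ be a closed Riemannian $n$-manifold, possibly disconnected, with a map $g:P\to T$. Suppose $P$ has a fundamental class with coefficients in $g^*\mathcal O$ such that $g_*[P]=f_*[X]$. Then for every $\Lambda>0$ there is a metric on $X$ with the following properties, where $C_n\ge1$ depends only on $n$.

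1. $\operatorname{vol}X\le C_n\operatorname{vol}P$.
2. For every $k$-cycle $z$ in $X$ with $1\le k<n$ and $\operatorname{vol}z\le\Lambda$, there is a $k$-cycle $z'$ in $P$ with $g_*[z']=f_*[z]$ and $\operatorname{vol}z'\le C_n\operatorname{vol}z$.

*Proof.* The statement is scale invariant, so assume $P$ has bounded geometry, and triangulate it by (T). Using a mapping cylinder, assume $P$ is a subcomplex of $T$. Put $T'=T^{(n-1)}$ and $K=T'\cup P$.

*A map covering $P$ once.* Give $X$ a CW structure with a single $n$-cell, and make $f$ cellular. Since $n\geq3$, we have $\pi_1T'=\pi_1T$. The relative Hurewicz theorem in the universal cover gives
$$\Pi:=\pi_n(T,T')=H_n(\tilde T,\tilde T';\mathbb Z).$$
The restriction of $f$ to the $n$-cell defines a cochain in $C^n(X;\Pi)$. By obstruction theory, a homotopy of $f$ can change this cochain by any coboundary.

By Poincaré duality, $H^n(X;\Pi)$ is the group of coinvariants of $\Pi$ under the orientation-twisted action of $\pi_1X$. Since $f$ is onto on $\pi_1$, this group is $H_n(T,T';\mathcal O)$. Under this identification, the class of our cochain is the image of $f_*[X]$.

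The image of $[P]$ is represented in $\Pi$ by a signed sum of one lift of each $n$-simplex of $P$. We may therefore change the cochain to this sum. Thus $f$ is homotopic to a map $F:X\to K$ that is a diffeomorphism over each open $n$-simplex of $P$.

*Smoothing.* Replace $T'$, up to homotopy equivalence relative to $P^{(n-1)}$, by a finite simplicial complex of dimension at most $n-1$. Embed $K$ in a standard simplex in $\mathbb R^m$.

Fix a small $\epsilon>0$ and a smooth function $\psi$ that vanishes on $(-\infty,\epsilon]$ and increases strictly afterwards. The map
$$\Psi(t)_i=\psi(t_i)\Big/\sum_j\psi(t_j)$$
is smooth on the $\epsilon/2$-neighbourhood of $K$ and takes values in $K$.

Choose a smooth $F_1:X\to\mathbb R^m$ within $\epsilon/2$ of $F$, equal to $F$ wherever $n+1$ coordinates of $F$ are at least $\epsilon/2$. Then $\Psi F_1$ is linearly homotopic to $F$ in $K$. It is still injective over the open $n$-simplices, because $\Psi$ is injective on the part of a simplex where all its coordinates exceed $\epsilon$. So we may assume $F$ is smooth.

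*The metric.* Fix $\lambda_0\geq1$. Choose a smooth function $\lambda\ge1$ on $\mathbb R^m$ with $\lambda=\lambda_0$ on $T'$ and $\int_P\lambda^n\le2\operatorname{vol}_{\rm Euc}P$. Give $X$ the metric
$$(\lambda\circ F)^2F^*g_{\rm Euc}+\delta g_X,$$
where $g_X$ is any metric. For small $\delta>0$, the area formula gives property 1.

If $\operatorname{vol}z\le\Lambda$, then $Fz$ has Euclidean volume at most $\operatorname{vol}z$. Its part outside $P$ has Euclidean volume at most $\Lambda/\lambda_0$. For $\lambda_0$ large, (FF) therefore gives a homologous simplicial cycle with no simplex outside $P$. This is the required $z'$. ∎

## 5. Theorem B for $2\le k\le n-2$

Write $n=p+q$ with $2\le p\le q$ and $k\in\{p,q\}$.

**Lemma 6.** For all $\delta,\Lambda>0$ there is a closed oriented Riemannian $n$-manifold $G$ of volume at most $\delta$, with a degree one map to $S^p\times S^q$, such that every $p$-cycle or $q$-cycle with nonzero image in $H_*(S^p\times S^q)$ has volume greater than $\Lambda$.

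*Proof.* Take the 4-dimensional mapping torus $M_0$ from Section 3. Degree 2 is the middle degree of both summands of $\mathcal L$. Lemmas 1 and 3 thus give $\operatorname{sys}_2M_0\ge c\ell$.

The graph $\Gamma$ is bipartite, and its column side has $a-b>0$ more vertices than its row side. So some nonzero integer combination of the oriented surfaces $\hat D_v$ on the column side has zero boundary. It has nonzero intersection number with some $c_v(y)$. Hence $H_2(B;\mathbb Q)\ne0$, and the Wang sequence gives $H_2(M_0;\mathbb Q)\ne0$.

As a principal circle bundle over an orientable 3-manifold, $M_0$ is parallelizable. Its intersection form is therefore even, unimodular and of signature zero, and its rank is positive. Such a form is a sum of hyperbolic planes. So there are integral classes $y_1,y_2$ with $y_1^2=y_2^2=0$ and $y_1y_2=1$.

Connected surfaces dual to these classes have trivial normal bundles. The Pontryagin–Thom construction gives a degree one map $M_0\to S^2\times S^2$ pulling the generators back to $y_1,y_2$.

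Let $G=M_0\times S^{p-2}\times S^{q-2}$, with unit spheres, omitting any factor $S^0$. The collapse maps $S^2\times S^{j-2}\to S^j$ give a degree one map $G\to S^p\times S^q$.

A cycle $z$ as in the statement is detected by $y_i\smile s$, where $s$ is the top class of the corresponding sphere factor ($s=1$ if that factor is omitted). By (FF), we may take $z$ simplicial in a product triangulation. Capping with a simplicial cocycle for $s$ and projecting to $M_0$ gives a 2-cycle detected by $y_i$, with no more simplices than $z$. Hence $\operatorname{vol}z\ge c\ell$.

Finally, scale lengths by $\ell^{-1/(n-1)}$. The volume becomes $O(\ell^{-1/(n-1)}\log^2\ell)$. Since $q\le n-2$, the cycles in question have volume at least $c\ell^{1/(n-1)}$. Let $\ell\to\infty$. ∎

Triangulate $X$, and let $\pi_j:X\to Y_j=X/X^{(j-1)}$ be the quotient map. The space $Y_j$ is $(j-1)$-connected, and $\pi_j$ is injective on $H_j$. For a large integer $N$, put
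$$T=Y_p\times(Y_q)^N,\qquad f=(\pi_p,\pi_q,\dots,\pi_q).$$
Number the factors $0,\dots,N$. Since $T$ is simply connected, $\mathcal O$ is $\mathbb Z$ or $\mathbb F_2$.

By the Künneth formula and the connectivity of the factors, $H_n(T;\mathcal O)$ is the sum of the groups $H_n$ of the factors and of mixed terms $H_p\otimes H_q$ from pairs of factors. There are no Tor terms or triple products in this degree. The mixed terms involve only bottom homology groups, whose classes are spherical by the Hurewicz theorem.

Let $f_i:X\to T$ agree with $f$ in coordinate $i$ and be constant in the others. It follows that
$$f_*[X]=\sum_{i=0}^N(f_i)_*[X]+\sum_{j=1}^t(h_j)_*[S^p\times S^q]\tag{3}$$
for some maps $h_j:S^p\times S^q\to T$.

Fix a metric $g_0$ on $X$ with $\operatorname{sys}_p,\operatorname{sys}_q\ge1$. Put
$$\varepsilon=N^{-1/n},\qquad\Lambda=N\varepsilon^q=N^{p/n}.$$
Let $P$ be the disjoint union of the following manifolds.

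- $X_0=(X,g_0)$, mapped to $T$ by $f_0$.
- $X_i=(X,\varepsilon^2g_0)$, mapped by $f_i$, for $1\le i\le N$.
- Manifolds $G_1,\dots,G_t$ from Lemma 6, mapped through the $h_j$. We choose them with total volume at most 1 and with cycle bound $C_n\Lambda$.

Then $\operatorname{vol}P\le2\operatorname{vol}(X,g_0)+1$. By (3), Proposition 5 applies. It gives a metric on $X$ whose volume is bounded independently of $N$.

Let $z$ be a nontrivial $p$-cycle or $q$-cycle of volume at most $\Lambda$ in this metric, and let $z'$ be the corresponding cycle in $P$. Since $\operatorname{vol}z'\le C_n\Lambda$, its components in the $G_j$ map to zero in $H_*(T)$.

If $z$ has dimension $p$, projection to factor 0 shows that the component of $z'$ in $X_0$ is nontrivial. So $\operatorname{vol}z'\ge1$.

If $z$ has dimension $q$, projection to the other factors shows that the component of $z'$ in *every* $X_i$ with $i\ge1$ is nontrivial. So $\operatorname{vol}z'\ge N\varepsilon^q=\Lambda$.

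Therefore $\operatorname{sys}_p\ge1/C_n$ and $\operatorname{sys}_q\ge N^{p/n}/C_n$. Letting $N\to\infty$ finishes this case. ∎

**Remark.** Freedman also phrases his question as asking for metrics of small volume on $\mathbb{CP}^2$ in which every surface of area at most 1, orientable or not, is null-homotopic. This follows too.

Let $y$ generate $H^2(\mathbb{CP}^2;\mathbb Z)$, and take
$$f=(2y,\ y\bmod2):\mathbb{CP}^2\to K(\mathbb Z,2)\times K(\mathbb F_2,2).$$
The mixed Künneth component of $f_*[\mathbb{CP}^2]$ lies in $\mathbb Z\otimes\mathbb F_2$ and vanishes because of the factor 2. So $P$ may consist of two copies of $\mathbb{CP}^2$, one mapped to each factor.

Give the first copy small volume and large integral 2-systole, which is possible by [KS]. Give the second small volume and large mod 2 systole. Proposition 5 holds for integral cycles with the same proof and the same metric, so both systoles of the resulting metric are large. A map from a closed connected surface to $\mathbb{CP}^2$ is null-homotopic exactly when its fundamental class maps to zero, integrally if the surface is orientable and mod 2 otherwise.

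## 6. Theorem B for $k=1$ and $k=n-1$

We use a simpler mapping torus. It is a variant of Freedman's example [F] that also has a nonorientable version.

**Lemma 7.** Let $n\ge3$, $\omega\in\{0,1\}$ and $0<\delta<1$. There are $\Lambda\ge1/\delta$ and a closed Riemannian $n$-manifold $G$ fibred over $S^1$ with the following properties. Here $\chi\in H^1(G)$ is pulled back from the generator for $S^1$, and $\Phi\in H_{n-1}(G)$ is its dual.

1. $w_1(G)=\omega\chi$ and $\operatorname{vol}G\le\delta\Lambda$.
2. Every 1-cycle detected by $\chi$ has length at least 1.
3. Every cycle representing $\Phi$ has volume at least $\Lambda$.

*Proof.* Fix generators of $SL_3(\mathbb Z)$, and put $Q=SL_3(\mathbb Z/3^{2i})$. The Cayley graphs of these groups are expanders [M]: every vertex set $S$ with $|S|\le|Q|/2$ has at least $c|S|$ outgoing edges.

Let $H$ be an orientable $(n-1)$-dimensional 1-handlebody with one handle for each generator. Let $Z$ be the double of its $Q$-cover, with a metric lifted from a fixed reflection-invariant metric on the double of $H$. The reflection $\rho$ of $Z$ commutes with $Q$.

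Let $\tau=I+3^iE_{12}\in Q$, which has order $3^i$, and let $G$ be the mapping torus of $\tau\rho^\omega$. Then $w_1(G)=\omega\chi$ and $\operatorname{vol}G\le C|Q|$. After a constant scaling, $G$ has bounded geometry.

Consider a loop of odd degree $m$ over $S^1$. Its length is at least $|m|$. If $|m|<3^i$, project it to $H$; this projection is uniformly Lipschitz. The resulting element of $SL_3(\mathbb Z)$ is conjugate to $\tau^{\pm m}\ne I$ in $Q$. It is thus a nonidentity matrix congruent to $I$ modulo $3^i$, so its word length is at least $ci$. In either case the loop has length at least $ci$ for large $i$.

Now choose a base point on $\partial H$. Its lifts in $Z\times0$ are fixed by $\rho$. They are the vertices of a graph mapped to $G$, with two kinds of edges. The horizontal edges are lifts of generator loops and form the Cayley graph. The vertical edges join $v$ to $\tau v$.

Let $z$ represent $\Phi$. Lemma 1 gives a cocycle $\alpha$ representing $\chi$ that is nonzero on at most $C\operatorname{vol}z$ edges. On the graph, $\alpha$ is the indicator of the vertical edges plus the coboundary of a vertex set $S$. Replacing $S$ by its complement, assume $|S|\le|Q|/2$.

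If $|S|\le|Q|/4$, then $\alpha=1$ on at least $|Q|/2$ vertical edges. Otherwise expansion shows that $\alpha=1$ on at least $c|Q|$ horizontal edges. Hence $\operatorname{vol}z\ge c|Q|$.

Scale lengths by $1/(ci)$. We may then take $\Lambda=c'|Q|/i^{n-1}$, which tends to infinity, and $\operatorname{vol}G\le C\Lambda/i$. ∎

Let $\gamma_1,\dots,\gamma_t$ be loops forming a basis of $H_1(X)$. Take $G_j$ from Lemma 7 with $\omega=w_1(X)(\gamma_j)$, using a common $i$ so that $\Lambda$ is the same for all $j$. Put
$$\mathcal V=\bigoplus_jH_{n-1}(G_j),\qquad \mathcal K=K(\mathcal V,n-1),\qquad T=X\times\mathcal K .$$
A homotopy class of maps to $\mathcal K$ is the same as a linear map from $H_{n-1}$ to $\mathcal V$.

Let $f=(\mathrm{id},\kappa):X\to T$, where
$$\kappa_*h=\sum_j(h\cdot\gamma_j)\Phi_j.$$
Since $n\ge3$, $f$ is an isomorphism on $\pi_1$. So $\mathcal O$ is the orientation system of $X$.

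Let $P=(X,g_0)\sqcup\bigsqcup_jG_j$, where $g_0$ is a fixed metric with $\operatorname{sys}_1\ge1$. Define $g:P\to T$ as follows. On $X$ it is $(\mathrm{id},\text{constant})$. On $G_j$, its first coordinate is $G_j\to S^1\xrightarrow{\gamma_j}X$, and its second corresponds to the inclusion $H_{n-1}(G_j)\subset\mathcal V$. By the choice of $\omega$, the system $g^*\mathcal O$ is the orientation system of $P$.

We check that $g_*[P]=f_*[X]$. The reduced integral homology of $\mathcal K$ is $\mathcal V$ in degree $n-1$ and zero in all other degrees up to $n$. Hence
$$H_n(T;\mathcal O)=H_n(X;\mathcal O)\oplus\big(H_1(X)\otimes\mathcal V\big).$$
Both classes have first component $[X]$. The second component is detected by the mod 2 classes $\beta\times u$, with $\beta\in H^1(X)$ and $u\in\mathcal V^*$. On both classes, $\beta\times u$ takes the value $\sum_j\beta(\gamma_j)u(\Phi_j)$. So they agree.

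Apply Proposition 5. Let $z$ be a nontrivial cycle in $X$ of volume at most $\Lambda$, with corresponding cycle $z'$ in $P$.

If $z$ has dimension 1, project to $X$. Either the component of $z'$ in $(X,g_0)$ is nontrivial, or its component in some $G_j$ is detected by $\chi_j$. So $z'$ has length at least 1.

If $z$ has dimension $n-1$, then $[z]\cdot\gamma_j=1$ for some $j$. Projection to $\mathcal K$ shows that the component of $z'$ in $G_j$ represents $\Phi_j$. So $\operatorname{vol}z'\ge\Lambda$.

Thus $\operatorname{sys}_1\ge1/C_n$ and $\operatorname{sys}_{n-1}\ge\Lambda/C_n$. Since $\Lambda\ge1/\delta$,
$$\frac{\operatorname{vol}X}{\operatorname{sys}_1\operatorname{sys}_{n-1}}\le C_n^3\big(\operatorname{vol}(X,g_0)+t\big)\delta .$$
Letting $\delta\to0$ completes the proof of Theorem B. ∎
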